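# Finite Covers and Property (T) for the Moduli of Enriques and K3 Surfaces

Claude

*Autonomous unpublished manuscript*

MSC: 14J28 (14F35, 20E18, 22D55)

The moduli space of complex Enriques surfaces has the form $(\mathcal D-H)/\Gamma$, with $\mathcal D$ a symmetric domain, $H$ an infinite union of hyperplanes and $\Gamma$ an arithmetic group. So does the moduli space of K3 surfaces with a primitive ample class of degree $2d$. In each case the orbifold fundamental group $G$ is an extension
$$1\to N\to G\to\Gamma\to1,\qquad N=\pi_1(\mathcal D-H).$$
The groups $G$ and $N$ are the analogues of the mapping class group and the Torelli group, and $N$ is not finitely generated. Allcock [1], [2] proved that the Enriques moduli space is aspherical, so that its homotopy type is determined by $G$. Here we show that $G$, unlike a mapping class group, inherits the rigidity of its arithmetic quotient. For Enriques surfaces, and for K3 surfaces with $d\ge10^6$, we prove the following.

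(*i*) The étale fundamental group of the moduli orbifold is the profinite completion of $\Gamma$. This holds exactly for K3 surfaces, and up to a finite abelian 2-group for Enriques surfaces (corollary 7).

(*ii*) After a finite cover, every complex local system on the moduli orbifold comes from an algebraic representation of the spin group (corollary 8).

(*iii*) $G$ has Kazhdan's property (T) (theorem 9).

In particular $G$ is neither residually finite nor linear. We prove this last statement for K3 surfaces of every degree $2d\ge4$ (theorem 10).

One idea underlies all these results. There is a relation in $G$ for each primitive isotropic vector in a certain convex cone. A finite quotient of $G$ sees such a vector only modulo some integer, so it cannot tell whether the vector lies in the cone. It therefore satisfies relations which are false in $G$.

&nbsp;

We begin by setting up the two cases together. Root lattices are negative definite and $U$ is the hyperbolic plane. The *divisor* of a lattice vector is the positive generator of its ideal of inner products, and vectors of divisor 1 are *unimodular*. For $f$ isotropic and $\mu\perp f$ there is the Eichler transformation
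$$E(f,\mu):x\mapsto x+(x\cdot f)\mu-(x\cdot\mu)f-\tfrac12\mu^2(x\cdot f)f .$$
We use Eichler's criterion over $\mathbb Z$ and $\mathbb Z_p$ (see [11], §3). It concerns an even lattice $U\oplus M$, where $U$ has isotropic basis $f,f'$ and $M$ contains a second copy of $U$. The group generated by $E(f,M)$ and $E(f',M)$ is transitive on the primitive vectors $x$ with given norm, divisor $n$, and class of $x/n$ in the discriminant group. It also contains the map which is $-1$ on $U\oplus U$ and $1$ on its complement.

Let $L=\langle e,r\rangle\oplus\Lambda$, where $e^2=0$, $e\cdot r=1$ and $r^2=-\nu$. In the *Enriques case* $\nu=1$ and $\Lambda=II_{1,9}$, so $L=I_{2,10}$. In the *K3 case* $\nu=2$ and $\Lambda=II_{1,17}\oplus\langle-2d\rangle$ with $d\ge2$. Let $\mathcal D$ be a component of $\{[w]:w^2=0,\ w\cdot\bar w>0\}\subset P(L\otimes\mathbb C)$. A *root* is a vector $s\in L$ of norm $-\nu$, and its *mirror* is $H_s=s^\perp\cap\mathcal D$. We write $H$ for the union of the mirrors. Let $\Gamma$ be the group of transformations of $\mathcal D$ induced by isometries of $L$ that act trivially on $L^*/L$. Then $(\mathcal D-H)/\Gamma$ is the moduli space, by [1], thm. 2, and [13], ch. 6.

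Put $e^*=r+\frac\nu2e$, which is isotropic. We identify $\mathcal D$ with the set of $Z=X+iY\in\Lambda\otimes\mathbb C$ with $Y$ in the positive cone, by $w=e^*+Z-\frac12Z^2e$. For an isotropic $f\in L$ put $h_f=w\cdot\bar w/2|w\cdot f|^2$. The *height* is $h=h_e=Y^2$.

Write a root as $s=ae^*+\lambda+be$ with $\lambda\in\Lambda$, and call $|a|=|s\cdot e|$ its *level*. If $a=0$ then $\lambda$ is a root and $H_s$ is the hyperplane $Z\cdot\lambda=-b$. This happens only in the K3 case. If $a\neq0$, put $c=\lambda/a$. The equation $\lambda^2+2ab=-\nu$ shows that no prime divides both $a$ and $\lambda$, so $c$ determines $\pm s$. The mirror is given by
$$(X-c)\cdot Y=0,\qquad Y^2=\nu/a^2+(X-c)^2. \tag{1}$$
Since $Y^\perp$ is negative definite, $h\le\nu/a^2$ on $H_s$. Equality holds on the connected set where $X=c$, which we call the *summit*. The same calculation applies to any isotropic $f\in L$, so
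$$h_f\le\nu/(s\cdot f)^2\ \text{ on }H_s\quad\text{if }s\cdot f\ne0. \tag{2}$$
For $m\ge 1$ put $\mathcal D^m=\{h>\nu/m^2\}-H$.

Fix an open chamber $C$ cut out of the positive cone by the roots of $\Lambda$. In the Enriques case $C$ is the whole cone. The set $B=\{Y\in C,\ h>\nu\}$ is convex and misses $H$, and we use it as a basepoint. An element of $G$ is an element $\gamma\in\Gamma$ together with a homotopy class of paths in $\mathcal D-H$ from $B$ to $\gamma B$. A *meridian* is a loop which follows a path (its *tail*) almost to a mirror, circles the mirror once and returns. The meridians generate $N$, and winding numbers map $N$ onto the free abelian group on the set of mirrors.

Let $\mathcal A$ be the group of isometries of $\Lambda$ that preserve $C$ and act trivially on $\Lambda^*/\Lambda$. This group and the translations $u_\lambda=E(e,\lambda):Z\mapsto Z+\lambda$ preserve $B$, so we may regard $\Lambda\rtimes\mathcal A$ as a subgroup of $G$.

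The reflection $\rho$ in $r$ is $Z\mapsto-\nu Z/Z^2$. Let $\tau\in G$ be its lift given by a small counterclockwise half-turn about $H_r$, made at a summit point $iY$ with $Y\in C$. This does not depend on $Y$, so $\tau$ commutes with $\mathcal A$. Its square $\sigma$ is a meridian. We write $\tau_\lambda=u_\lambda\tau u_\lambda^{-1}$ and $\sigma_\lambda=\tau_\lambda^2$, and we let $G_1$ be the subgroup generated by $\Lambda$ and $\tau$.

**Lemma 1.** *Let $F\in\Lambda\cap\overline C$ be primitive and isotropic. Then $y_F=\tau u_F\tau$ lies over $E(\frac2\nu e^*,F)$, is represented by a constant path at a point of $B\cap y_FB$, and commutes with $u_F$.*

*Proof:* The first claim holds because $\rho e=\frac2\nu e^*$. Choose a real isotropic $F'$ with $F\cdot F'=\nu/2$ and with $F+\epsilon F'\in C$ for small $\epsilon>0$. Consider the points $Z=\zeta F-\theta^{-1}F'$ with $\zeta,\theta$ in the upper half-plane. In these coordinates $\rho$ exchanges $\zeta$ and $\theta$, and $u_F$ adds 1 to $\zeta$. Also
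$$h=\nu\,\mathrm{Im}\,\zeta\ \mathrm{Im}\,\theta/|\theta|^2,\qquad h_F=4\,\mathrm{Im}\,\zeta\ \mathrm{Im}\,\theta/\nu .$$

Let $\Omega$ be the bidisc of radius 2 about $(iM,iM)$. For large $M$ we have $Y\in C$, $h>\nu/4$ and $h_F>\nu$ on $\Omega$. By (2), a mirror meeting $\Omega$ is $u_\lambda H_r$ for some $\lambda\perp F$. If $\lambda\notin\mathbb ZF$, the component of $X-\lambda$ orthogonal to $F$ and $F'$ has norm $\lambda^2\le-2$. Its other component is orthogonal to $Y$, so (1) would give $h\le0$. Therefore $\Omega\cap H$ is the set where $\delta=\zeta-\theta$ is an integer. Since $\delta$ has convex fibers, homotopy classes of paths in $\Omega-H$ can be read off in the $\delta$-plane.

Start at $p=(iM+i/2,\,iM)\in B$. Along the path for $\tau u_F\tau$, the coordinate $\delta$ goes from $i/2$ through $-1/2$ to $-i/2$, then straight to $-1-i/2$, and then through $-1/2$ again to $-1+i/2$. The two crossings of the real axis cancel. So the path is homotopic to the segment $(iM+i/2,\,iM+t)$, $0\le t\le1$, which lies in $B$. This proves the second claim.

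The images of $y_F$ and $u_F$ in $\Gamma$ commute, both being Eichler transformations based at $F$. The segment from $p$ to $p+F$ and its image under $y_F$ both lie in $B$. Hence $y_F$ and $u_F$ commute in $G$. ∎

For $F$ as in the lemma, we refer to the maps $Z\mapsto Z+itF$, $t\ge0$, as *pushing*. The centralizer $\Gamma_F$ of $u_F$ in $\Gamma$ commutes with pushing and preserves the plane $\langle e,F\rangle$. Let $\mathcal D_F$ be the complement in $\mathcal D$ of the mirrors whose roots are orthogonal to this plane. Pushing preserves $B$ and $\mathcal D_F$, and sends $h$ and $h_F$ to infinity. By (2) it eventually moves any compact set off all the other mirrors. Pushing paths and homotopies therefore defines a homomorphism
$$\pi_1^{\rm orb}(\mathcal D_F/\Gamma_F)\to G \tag{3}$$
which takes meridians to meridians. The elements $u_\lambda$ and, by lemma 1, $y_F$ are the images of the elements defined by the same constant paths.

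We call $F$ *clean* if it is also unimodular and orthogonal to no root of $\Lambda$. In the Enriques case this is automatic. For clean $F$ we have $\mathcal D_F=\mathcal D$, so (3) lifts $\Gamma_F$ to $G$. In particular,
$$\langle y_F,\Lambda\rangle\to\Gamma\ \text{ is injective when $F$ is clean.} \tag{4}$$
In this situation pushing eventually moves any compact set into $B$. Hence any $g\in\langle y_F,\Lambda\rangle$ conjugates a meridian with tail $Z+itF$ to the meridian with tail $gZ+itF$.

**Lemma 2.** *In the Enriques case $\tau$ commutes with $\tau_\alpha$ whenever $\alpha^2=-2$. In both cases every loop in $\mathcal D^1$ lies in $G_1$, and the image of $G_1$ in $\Gamma$ contains the reflections in all roots of level 0.*

*Proof:* Let $\alpha\in\Lambda$ have norm $-2$. In the K3 case suppose that it is a simple root of $C$. Choose $Y_0\in\overline C$ of norm 2 with $Y_0^\perp\cap\Lambda=\mathbb Z\alpha$, and consider the half-plane of points $-x\alpha+itY_0$ with $t>0$. By (1), mirrors of level $m>0$ can meet it only in semicircles of radius $\sqrt{\nu/2}\,/m$ centered on $\frac1m\mathbb Z$. In the K3 case the mirrors of level 0 meet it in the lines $2x\in\mathbb Z$.

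In the Enriques case $\mathcal D^1=B$. The level 1 semicircles centered at $0$ and $-1$ cross at right angles, and the region above them with $-1\le x\le0$ misses $H$. We may slide the half-turns $\tau$ and $\tau_\alpha$ along these arcs to the crossing, where they visibly commute.

In the K3 case the mirrors $Z\cdot\alpha=j$, $j\in\mathbb Z$, cut the wall $Y\cdot\alpha=0$ of $B$ into strips. Let $\beta_j$ be the counterclockwise half-turn about the $j$th mirror. Its path crosses the strip $j-1<Z\cdot\alpha<j$. The path for $\beta_j\beta_{j+1}$ crosses this strip twice, so $\beta_j\beta_{j+1}=u_\alpha$.

The triangle $0<x<\frac12$, $x^2+t^2>1$ misses $H$, and the half-turns about its sides are $\beta_0$, $\beta_1$ and $\tau$. At its finite vertices the root systems are $A_1^2$ and $A_2$. These give the braid relations [8]
$$\beta_0\tau=\tau\beta_0,\qquad \beta_1\tau\beta_1=\tau\beta_1\tau .$$
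Hence $u_\alpha^{-1}\tau u_\alpha=\beta_1^{-1}\tau\beta_1=\tau\beta_1\tau^{-1}$. So $\beta_1$, and with it every $\beta_j$, lies in $G_1$.

As $\alpha$ and $j$ vary, the images of the $\beta_j$ generate the group generated by all level 0 reflections. A generic loop in $\mathcal D^1$ crosses the real walls one strip at a time, so it is a product of $\beta_j$'s and a translation. ∎

The next lemma is the only source of the bound on $d$.

**Lemma 3.** *In the K3 case, suppose $d\ge10^6$.*

(*a*) *For $\ell=2$ and $\ell=3$ there are clean vectors $F,F'$ with $F\cdot F'=\ell$.*

(*b*) *For $n=1$, and also for $n=2$ if $d\equiv1\pmod 4$, there are a unimodular isotropic $F\in\overline C$ and a root $\alpha\in\Lambda$ such that $\alpha\cdot\Lambda=\alpha\cdot F^\perp=n\mathbb Z$ and the roots of $\Lambda$ orthogonal to $F$ are the $\pm\alpha+jF$.*

*Proof:* For the three situations $\ell=2$, $\ell=3$ and (*b*), let $(S,K)$ be
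$$(U(2),\ D_8\oplus E_8),\qquad(U(3),\ A_2\oplus E_6\oplus E_8),\qquad(U\oplus A_1,\ E_7\oplus E_8).$$
In (*a*) put $n=1$. The lattices $S$ and $T=U\oplus K$ have opposite discriminant forms, so they are orthogonal complements in $II_{2,18}$. The complement of any primitive $v\in II_{2,18}$ of norm $2d$ is isometric to $\Lambda$. We will choose $v$ in $T$.

In the three situations $K^*$ has 312, 351 and 211 pairs of nonzero vectors $\pm\mu$ with $\mu^2\ge-2$. Let $p$ be the prime 499. The form on $K/pK=K^*/pK^*$ is nondegenerate in at least 15 variables. By the usual count of points on quadrics, a hyperplane contains less than $1/400$ of any level set. So we can choose $\kappa$ with $\kappa^2\equiv2d/n^2\pmod p$ and with $\kappa\cdot\mu\not\equiv0\pmod p$ for all these $\mu$. We take $\kappa\in K$ if $n=1$ and $\kappa\in K^*-K$ if $n=2$. Then $\kappa^2\equiv 2d/n^2$ modulo 2 as well.

If $f,f'$ is the standard basis of $U\subset T$, there is therefore an integer $t$ such that $v_0=pf'+tf+\kappa$ has norm $2d/n^2$. We have $v_0\cdot T=\mathbb Z$, and $v=nv_0$ is primitive in $T$.

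Suppose $x\in T^*$ is orthogonal to $v$ and $x^2\ge-2$. The Cauchy–Schwarz inequality in the definite space $v^\perp\subset T\otimes\mathbb R$ gives
$$(x\cdot f)^2\le 2p^2/v_0^2=n^2p^2/d<1 .$$
So $x=bf+\mu$ with $\mu\in K^*$, $\mu^2\ge-2$ and $bp+\kappa\cdot\mu=0$. This forces $x=0$.

Now identify $\Lambda$ with the complement of $v$ in $II_{2,18}$. If a root of $\Lambda$ is orthogonal to a nonzero vector of $S\otimes\mathbb R$ of nonnegative norm, its projection to $S^*$ has norm at most 0. Its projection to $T^*$ is then such an $x$, so the root lies in $S$.

If $n=1$, the condition $v\cdot T=\mathbb Z$ implies that $\Lambda$ projects onto $S^*$. If $n=2$ and $\alpha$ generates $A_1$, then $v_0+\alpha/2\in II_{2,18}$, so $\alpha$ has divisor 2 in $\Lambda$. For (*a*) take the isotropic basis $F,F'$ of $U(\ell)$. These vectors are unimodular, and the segment joining them meets no wall because $U(\ell)$ has no roots. For (*b*) take $F$ in $U\subset S$ and $\alpha$ in $A_1$. In each case we move the vectors into $\overline C$ by the Weyl group and $\pm1$. ∎

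From here through theorem 9 we assume $d\ge10^6$ in the K3 case. Limits of vectors of $\Lambda$ are taken in $\hat\Lambda=\Lambda\otimes\hat{\mathbb Z}$.

**Lemma 4.** *The closure of $\mathcal A$ in $O(\hat\Lambda)$ is transitive on the unimodular vectors of each norm. In particular every unimodular isotropic vector of $\hat\Lambda$ is a limit of clean vectors. In the Enriques case, if $F,F'$ are clean and $F\cdot F'=1$, then $(-F,-F')$ is a limit of such pairs. The differences of clean vectors generate $\Lambda$, and $\mathcal A$ has a finitely generated subgroup which is Zariski dense in $SO(\Lambda\otimes\mathbb R)$.*

*Proof:* If $F$ is clean then $C$ is the only chamber with $F$ in its closure, so every $E(F,\mu)$ lies in $\mathcal A$. The closure of $\mathcal A$ therefore contains $E(F,\mu)$ for every $\mu\in F^\perp\otimes\mathbb Z_p$, acting trivially at the other primes.

For each $p$ there are clean $F,F'$ with $p\nmid F\cdot F'$. They span a hyperbolic plane in $\Lambda\otimes\mathbb Z_p$. Its complement has an even unimodular summand of rank at least 8, and so contains another hyperbolic plane. Eichler's criterion now gives the first three assertions.

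Every unimodular isotropic vector of $\Lambda\otimes\mathbb Z_p$ is a difference of two others, and these vectors generate $\Lambda\otimes\mathbb Z_p$. This gives the fourth assertion. Finally, the $E(F,\mu)$ and the $E(F',\mu)$ form lattices in two opposite horospherical subgroups, so they generate a Zariski dense group. ∎

**Lemma 5.** *$G_1$ contains $N$ and has finite index in $G$. In the Enriques case it is transitive on the mirrors.*

*Proof:* Call a meridian of a mirror of level $m>0$ *high* if its tail runs in $\mathcal D^m$ to a summit point lying on no other mirror. Say that a mirror is *above* a loop if it meets a vertical ray $\{X+itY:t\ge1\}$ issuing from a point $X+iY$ of the loop. Only finitely many mirrors are above a given loop, all of positive level, and a small perturbation introduces no new ones.

First we claim that every loop is a product of loops in $\mathcal D^1$ and high meridians, with either orientation, of the mirrors above it. By (1), each mirror of positive level lies in its own real hypersurface $(X-c)\cdot Y=0$ and meets each vertical line at most once. The other mirrors lie in the hypersurfaces $Y\cdot\alpha=0$.

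Perturb the loop so that it crosses the hypersurfaces of the mirrors above it transversely, each time at a point on none of the countably many other hypersurfaces. Raising the loop vertically into $\mathcal D^1$ expresses it as a product of loops in $\mathcal D^1$ and meridians with vertical tails. Slide the endpoint $X+iY$ of such a tail along its mirror, moving $X$ linearly to $c$ and rescaling $Y$. This changes neither the direction of $Y$ nor $X\cdot Y/\sqrt{Y^2}$, so the tail stays off all the other hypersurfaces. The result is a high meridian, which proves the claim.

Next we claim that two high meridians of one mirror $H_s$, of level $m$, are conjugate by a loop with only mirrors of level less than $m$ above it. Join their endpoints by a path in the summit. The vertical rays from this path meet no other mirror of level $\ge m$, since distinct mirrors have disjoint summits. The same holds for nearby paths. Perturb the path within $H_s$ so that it avoids the other mirrors, and then raise it slightly. Together with the two tails this gives the required loop.

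By these claims, lemma 2 and induction on the level, it suffices to find one high meridian in $G_1$ for each mirror. At level 1 we use the $\sigma_\lambda$. It follows that every loop in $\mathcal D^2$ lies in $G_1$.

Now let $s=ae^*+\lambda+be$ have higher level, and let $F$ be clean. The element $y_F$ fixes $F$ and sends $e$ to $e+\frac2\nu F$. Some translation fixes $e$ and sends $F$ to $F-e$. So the orbit of $e$ under $\langle y_F,\Lambda\rangle$ consists of all primitive $e'=pe+qF$ with $q\in\frac2\nu\mathbb Z$.

In the K3 case we may therefore arrange $e'\cdot s=0$. In the Enriques case $a$ is odd and $\lambda$ is nonzero modulo every prime dividing $a$. By lemma 4 we may choose $F$ with $\lambda\cdot F$ prime to $a$, and then arrange $e'\cdot s=1$. Take $g\in\langle y_F,\Lambda\rangle$ with $ge'=e$.

Let $Z=c+iY$ be a general summit point with $Y\in C$ and $Y\cdot F$ small. The other mirrors meet $c+iC$ in real codimension at least 2, so $Z+itF$ is the tail of a high meridian. Its conjugate by $g$ has tail $gZ+itF$, and
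$$h(gZ)=h_{e'}(Z)=\frac{\nu}{(e'\cdot s)^2+(aq\,Y\cdot F)^2}>\frac\nu4 .$$
The conjugate is thus a loop in $\mathcal D^2$ and lies in $G_1$. This proves $N\subset G_1$.

We have also moved $s$ by $G_1$ to level 0 in the K3 case, and to level 1 in the Enriques case. This proves the transitivity claim. It also shows that the image of $G_1$ contains the reflections in all roots. These generate an infinite normal subgroup of $\Gamma$, which has finite index by Margulis's normal subgroup theorem [16]. ∎

The central result is the following. Its hypothesis holds automatically for finite or profinite targets. We will also apply it to isometry groups of Hilbert spaces.

**Theorem 6.** *Let $\phi$ be a homomorphism from $G_1$ to a Hausdorff topological group, whose restriction to $\Lambda$ is continuous for the profinite topology. Then $\phi(N)$ is a finite abelian 2-group in the Enriques case, and is trivial in the K3 case.*

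*Proof:* We omit $\phi$ from the notation. Any relation among $\tau$ and the $u_\lambda$ passes to limits of the vectors $\lambda$.

Consider the Enriques case. Let $F$ be clean and put $z=u_F$ and $y=y_F$. By lemma 1, $y$ commutes with $z$. Since $-F$ is a limit of clean vectors, $y'=\tau z^{-1}\tau$ also commutes with $z$. Hence so does $yy'^{-1}=\tau z^2\tau^{-1}$. This says that $z^2$ commutes with $\tau^{-1}z\tau=\sigma^{-1}y$, and therefore with $\sigma$. The clean vectors generate $\Lambda$, so $\sigma_\lambda$ depends only on the class of $\lambda$ in $\Lambda/2\Lambda$.

The element $\tau\tau_F=yz^{-1}$ commutes with $z$, so $\tau\tau_F=\tau_{-F}\tau$. This gives $\tau\sigma_F\tau^{-1}=\sigma_{-F}=\sigma_F$. By lemma 2, $\tau$ also commutes with $\sigma_\alpha$ when $\alpha^2=-2$. By lemma 4, $\mathcal A$ has two orbits of nonzero classes in $\Lambda/2\Lambda$, distinguished by the norm modulo 4. They are represented by $F$ and $\alpha$. So $\tau$ commutes with every $\sigma_\lambda$.

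It follows that the $\sigma_\lambda$ generate an abelian normal subgroup $\Sigma$ of $\phi(G_1)$. On it $\tau$ acts trivially and $\Lambda$ acts by translating the subscripts. Lemma 5 shows that every meridian is conjugate in $G_1$ to $\sigma^{\pm1}$, so $\Sigma=\phi(N)$.

Now let $F'$ be clean with $F\cdot F'=1$, and put $x=u_{F'}$. The isometry underlying $xy$ preserves the dual planes $\langle e,F\rangle$ and $\langle e^*,F'\rangle$, and is trivial on their complement. It has trace 0 and determinant 1 on $\langle e,F\rangle$. So $(xy)^4=1$ by (4). Passing to the limit $(-F,-F')$ gives $(y'x^{-1})^4=1$.

We have $yy'=\tau\sigma_F\tau=\sigma_0\sigma_F$, and hence $y'x^{-1}=(xy)^{-1}\sigma_{F'}\sigma_{F+F'}$. Since $xy$ translates subscripts by $F+F'$, taking fourth powers gives
$$(\sigma_0\,\sigma_F\,\sigma_{F'}\,\sigma_{F+F'})^2=1 .$$
Thus $\Sigma$ is a cyclic module over the group ring $\mathbb Z[\Lambda/2\Lambda]$, annihilated by all the elements $2(1+[F])(1+[F'])$.

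Write $\Lambda=U\oplus E_8$. Every $\mathcal A$-orbit in $\Lambda/2\Lambda$ meets $E_8/2E_8$, so every character of $\Lambda/2\Lambda$ is trivial on some such pair $F,F'$. These elements therefore generate the unit ideal once 2 is inverted. So the finitely generated group $\Sigma$ is a finite 2-group.

Now consider the K3 case. For $F\in\overline C$ unimodular and isotropic, and $\mu\in F^\perp\subset\Lambda$, put
$$k(F,\mu)=[\,u_\mu,\ y_Fu_\mu y_F^{-1}\,]\;u_F^{-\mu^2},$$
where $[g,g']=gg'g^{-1}g'^{-1}$. This lies in $N$, because $[E(e,\mu),E(e+F,\mu)]=E(e,\mu^2F)$. By (4) it is trivial when $F$ is clean.

In general $F$ is a limit of clean vectors $F_j$. Choose $\lambda_j$ with $\lambda_j\cdot F_j=1$. Then $\mu$ is the limit of the vectors $\mu-(\mu\cdot F_j)\lambda_j\in F_j^\perp$. So $\phi$ kills $k(F,\mu)$ for all $F$ and $\mu$.

We compute $k(F,\mu)$ for $F$, $\alpha$ and $n$ as in lemma 3(*b*), with $\mu\cdot\alpha=n$. Define real functions $x_1,x_2$ on $\mathcal D$ by
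$$w\cdot(\alpha-x_1e-x_2F)=0 .$$
Real Eichler transformations translate them, so $\mathcal D\cong\mathbb R^2\times H_\alpha$. Thus $\mathcal D_F\to\mathbb R^2-\mathbb Z^2$ is a homotopy equivalence. After adding a multiple of $F$ to $\alpha$, we may suppose that $B$ maps into the strip $0<x_2<1$.

On this plane $u_F$ acts trivially, $u_\mu$ translates by $(n,0)$, and $y_F$ is the shear $(x_1,x_2)\mapsto(x_1,x_1+x_2)$. The strip meets its sheared image in a convex set containing $(0,\frac12)$. By lemma 1, $y_F$ is therefore given by the constant path at that point. So $k(F,\mu)$ is the image under (3) of the boundary of the parallelogram with corner $(0,\frac12)$ and sides $(n,0)$ and $(n,n)$. This encloses one point from each class of $\mathbb Z^2/n\mathbb Z^2$.

If $n=1$ then $k(F,\mu)$ is a meridian of a root of divisor 1. If $n=2$ it is a product of four meridians, three for roots of divisor 1 and one for a root of divisor 2.

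The image of $G_1$ contains $E(e,\Lambda)$ and $E(e^*,\Lambda)$, so by Eichler's criterion it is transitive on the roots of each divisor. Divisor 2 occurs only if $d\equiv1\pmod4$, since the element of order 2 in $L^*/L$ has norm $-d/2$ modulo 2. Taking $n=1$ and then, if necessary, $n=2$, we conclude that $\phi$ kills every meridian. ∎

**Corollary 7.** *Let $R$ be the intersection of the finite-index subgroups of $G$. In the K3 case $R=N$, and the map of profinite completions $\hat G\to\hat\Gamma$ is an isomorphism. In the Enriques case $R\subset N$, and the kernel of $\hat G\to\hat\Gamma$ is the finite abelian 2-group $N/R$.*

*Proof:* We have $R\subset N$ because $\Gamma$ is residually finite. The kernel of $\hat G\to\hat\Gamma$ is the closure of the image of $N$. Now apply theorem 6 to $G_1\to\hat G$. ∎

Kneser [14] proved that every arithmetic subgroup of $\mathrm{Spin}(L\otimes\mathbb Q)$ is a congruence subgroup. So every connected finite étale cover of the K3 moduli stack is dominated by one defined by a spin level structure. Some restriction on the degree is necessary. In degree 2, a meridian of the nodal divisor acts nontrivially on the cohomology of the branch sextic.

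In the Enriques case $N/R$ is not trivial. Borcherds [5] found a form of weight 4 with divisor $H$, and the locus where it equals 1 in the cone over $\mathcal D$ gives a finite cover ramified along $H$. We have not found the exact order of $N/R$.

The closest earlier result is Toledo's [19]. He showed that meridians have bounded order in finite quotients, for certain smooth totally geodesic divisors in compact quotients of type IV domains. Hu and Wu [12] recently used this to construct projective surfaces with infinite $\pi_1$ and trivial étale $\pi_1$. Those arguments apply theorems of Deligne and Raghunathan to the stabilizer of a mirror, which there is a central extension of a lattice. Here the mirrors cross, and their stabilizers are no longer of that form.

**Corollary 8.** *Every finite-dimensional representation of a finite-index subgroup of $G$, over any field, kills $R$. Over $\mathbb C$ it agrees, on a smaller finite-index subgroup, with the pullback of an algebraic representation of $\mathrm{Spin}(L\otimes\mathbb C)$.*

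*Proof:* Finitely generated linear groups are residually finite, which gives the first claim. Since $G/R$ is residually finite and $N/R$ is finite, a finite-index subgroup of $G/R$ embeds in $\Gamma$. A smaller one lifts to an arithmetic subgroup of the spin group. This has real rank 2, so Margulis superrigidity [16] gives the second claim. ∎

Carlson and Toledo [10] conjectured that the analogous groups for smooth hypersurfaces are in general not linear. Corollary 8 proves this for the present moduli spaces, and describes all their local systems up to finite covers.

&nbsp;

We turn to unitary representations. The work here is to reduce to the situation of theorem 6.

**Theorem 9.** *$G$ has Kazhdan's property (T).*

*Proof:* It suffices to treat the finitely generated group $G_1$. By Shalom's theorem [18], it is enough to show that the reduced cohomology $\overline H^1(G_1,\pi)$ vanishes for every irreducible unitary representation $(\pi,V)$.

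A homomorphism $G_1\to\mathbb Z\subset\hat{\mathbb Z}$ kills $N$ by theorem 6. It is then trivial, because the lattice $G_1/N$ has property (T). This deals with the trivial representation, so we may suppose that $\pi$ has no nonzero invariant vector.

Put $\mathcal A_1=\mathcal A\cap G_1$ and $P=\Lambda\rtimes\mathcal A_1$. We need two facts about a finitely generated group $\Delta\subset SO(\Lambda)$ which is Zariski dense, and hence unbounded and strongly irreducible. First, $\Delta$ preserves no probability measure on the dual projective space. So the pair $(\Lambda\rtimes\Delta,\Lambda)$ has relative property (T) by [9], and $\Lambda$ fixes a point in any affine isometric action of $\Lambda\rtimes\Delta$ on a Hilbert space. Second, Haar measure is the only nonatomic $\Delta$-invariant probability measure on the torus dual to $\Lambda$, by [4]. By lemma 4, every finite-index subgroup of $\mathcal A_1$ contains such a $\Delta$.

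Fix a reduced cohomology class. By the first fact it contains cocycles $b$ vanishing on $\Lambda$. Such a cocycle is determined by $b(\tau)$, and these values form a closed affine subspace of $V$. Let $b$ be the unique one minimizing $\|b(\tau)\|$. For $a\in\mathcal A_1$ consider the cocycle
$$g\mapsto\pi(a)\,b(a^{-1}ga)=b(g)+(\pi(g)-1)\,b(a).$$
It lies in the same class and vanishes on $\Lambda$. It has the same norm at $\tau$, since $a$ commutes with $\tau$. So it equals $b$, which means that $b(a)$ is invariant and hence zero. From now on $G_1$ acts on $V$ by the affine action defined by $b$. The subgroup $P$ acts linearly, and we must find a fixed point of $G_1$.

For $Q\subset P$ let $V_Q$ be the closure of the set of vectors with finite $Q$-orbit, and write $V_F$ for $V_{\langle u_F\rangle}$. An element of $G_1$ centralizing $Q$ preserves $V_Q$. So $\tau$ preserves $V_{\mathcal A_1}$ and $y_F$ preserves $V_F$.

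If $v$ has finite $\mathcal A_1$-orbit, its spectral measure for $\Lambda$ is invariant under some $\Delta$. Its atoms have finite orbits, so they are characters of finite order. The rest of the measure is a multiple of Haar measure. The component of $v$ fixed by $j!\,\Lambda$ has finite $P$-orbit for every $j$. Taking closures, we see that every $v\in V_{\mathcal A_1}$ has the form
$$v=v_0+v_1,\qquad v_0\in V_P,\qquad u_\lambda v_1\to0\text{ weakly as $\lambda$ leaves finite sets.}$$
If also $v\in V_F$, then $u_F^{j!}v_1\to v_1$, so $v_1=0$. Thus for every clean $F$,
$$V_{\mathcal A_1}\cap V_F=V_P. \tag{5}$$

Let $V_+=V_P\cap\tau^{-1}V_P$. We show first that it is not empty. The vector $\xi=\tau(0)$ is fixed by $\mathcal A_1$, so $\xi=\xi_0+\xi_1$ as above. Put $\eta=\tau^{-1}(\xi_0)\in V_{\mathcal A_1}$.

Given a clean $F$, Zariski density provides clean vectors $F_j\equiv F\pmod{j!}$ such that every proper subspace of $\Lambda\otimes\mathbb Q$ contains only finitely many of them. The vector $y_{F_j}(0)=\tau(u_{F_j}\xi)$ is fixed by $u_{F_j}$, by lemma 1. These vectors converge weakly to $\tau(u_F\xi_0)=y_F(\eta)$.

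A character of $\Lambda$ of infinite order kills only finitely many $F_j$. One of finite order eventually takes the same value on $F_j$ as on $F$. By the spectral theorem, the projections onto the $u_{F_j}$-fixed vectors therefore converge strongly to a projection onto a space of $u_F$-fixed vectors. Hence $u_F$ fixes $y_F(\eta)$, and so it fixes $\eta$. By (5) we have $\eta\in V_P$, and therefore $\eta\in V_+$.

Next we show that $G_1$ preserves $V_+$. Let $v\in V_+$ and let $F$ be clean. Then $u_F\tau v$ and $u_F^{-1}v$ lie in $V_P$. The vectors
$$\tau(u_F\tau v)=y_Fv\qquad\text{and}\qquad\tau^{-1}(u_F^{-1}v)=y_F^{-1}(\tau v)$$
lie in $V_{\mathcal A_1}$ by their first descriptions and in $V_F$ by their second. By (5) they lie in $V_P$. So $u_F\tau$ and its inverse preserve $V_+$. The elements $u_F\tau$ generate $G_1$, because the differences of clean vectors generate $\Lambda$.

Thus $V_+$ is a nonempty closed invariant affine subspace. Give its isometry group the topology of pointwise convergence. Since $V_+\subset V_P$, the action of $\Lambda$ is continuous for the profinite topology. By theorem 6, $N$ acts on $V_+$ through a finite group, so its fixed set is a nonempty closed affine subspace. The group $G_1/N$ acts on this subspace and has property (T), so it fixes a point. ∎

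The choice of a minimal cocycle adapts a device of Shalom and Mimura for elementary matrix groups; see [17].

&nbsp;

When $d$ is small there may be no clean vectors. Lemma 1 is still available, and it suffices for the following.

**Theorem 10.** *For every $d\ge2$, the fundamental group of the moduli stack of polarized K3 surfaces of degree $2d$ is not residually finite. In particular it is not linear over any field.*

*Proof:* Write $\Lambda=II_{1,17}\oplus\mathbb Zv$ with $v^2=-2d$. There are two definite even unimodular lattices of rank 16. So the closure of a Weyl chamber of $II_{1,17}$ contains two distinct primitive isotropic vectors $F$ and $F'$. Put $\ell=F\cdot F'>0$.

A root $x+jv$ of $\Lambda$ with $j\ne0$ has $x^2=2dj^2-2>0$. It is therefore orthogonal to no nonzero vector in the closed positive cone of $II_{1,17}$. So we may suppose $F,F'\in\overline C$, and all roots orthogonal to $F$ or to $F'$ lie in $II_{1,17}$. A chamber with $F$ in its closure is determined by the signs on it of the roots orthogonal to $F$. These roots are fixed by $E(F,v)$, so $E(F,v)\in\mathcal A$. Likewise $E(F',v)\in\mathcal A$.

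Consider the isotropic vectors
$$[p,q]=p^2F+pq\,\ell v+q^2d\ell F' .$$
The map $E(F,tv)$ sends $[p,q]$ to $[p+d\ell tq,\,q]$, and $E(F',tv)$ sends it to $[p,\,q+tp]$. Let $a\in\hat{\mathbb Z}^\times$ have component $1+6d\ell$ at the primes dividing $6d\ell$, and component 2 at the others. The closure of $\mathcal A$ contains maps carrying
$$[1,0]\to[1,1]\to[a,1]\to[a,0].$$
So $a^2F$ is a limit of primitive isotropic vectors in $\overline C$. The element $a^2-1$ is nonzero at every prime and a unit at almost all of them. It therefore divides some integer $k\ne0$ in $\hat{\mathbb Z}$.

Put $z=u_F$ and work in any finite quotient of $G$. By lemma 1, both $\tau z\tau$ and $\tau z^{a^2}\tau$ commute with $z$. Hence so does $\tau z^{a^2-1}\tau^{-1}$. It follows that $z^k$ commutes with $\tau^{-1}z\tau=\sigma^{-1}y_F$, and so with $\sigma$. Thus $\sigma_{kF}\,\sigma^{-1}$ dies in every finite quotient. It is nontrivial in $G$, because it winds once around $H_r$. ∎

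&nbsp;

*Notes:* The bound $10^6$ is not meant to be sharp. We do not know the least degree in which corollaries 7 and 8 and theorem 9 hold.

Several ingredients have known antecedents. The model $I_{2,10}$ is Allcock's [1], and it is what lets the two cases run in parallel. The relation in lemma 1 is a form of the affine braid relation, which appears in van der Lek's description [15] of fundamental groups of arrangements in tube domains. The geometry of (1) is familiar from Bridgeland's work on stability conditions [7]. In that language $\tau$ corresponds to the twist in the structure sheaf, and $u_\lambda$ to tensoring with a line bundle. Finding generators by induction on the distance of a mirror from a cusp is a method of Allcock and Basak [3]. Choosing a polarization so as to avoid short vectors, as in lemma 3, is in the spirit of [6].
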